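\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\title{Products of smooth and continuous valuations on manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\eps{\varepsilon}
\def\lam{\lambda}
\def\pt{\partial}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\ca{\mathcal{A}}
\def\ck{\mathcal{K}}
\def\ct{\mathcal{T}}
\newcommand\supp{\operatorname{supp}}
\newcommand\Aff{\operatorname{Aff}}
\renewcommand\qedsymbol{Q.E.D.}

\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\maketitle\setcounter{section}{-1}
\begin{abstract}
Alesker and Fu constructed a canonical product of smooth valuations on a manifold. We extend it to the case when one factor is an arbitrary continuous valuation. On the way we prove Alesker's conjecture that polynomial valuations are dense in the space of all continuous valuations on convex sets. On a linear space we also determine the largest algebra of valuations which can be multiplied by all continuous ones.
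\end{abstract}
\tableofcontents

\section{Introduction.}
The classical regularity assumption on a valuation on convex compact sets is continuity in the Hausdorff metric; see \cite{schneider}, Chapter 6. The algebraic theory of valuations has been developed for the much smaller class of smooth valuations. Alesker defined their product on a linear space \cite{poly}, \cite{part1}. Alesker and Fu \cite{AF} proved that it does not depend on coordinates, so that the space $V^\infty(X)$ of smooth valuations on any manifold $X$ is a commutative associative topological algebra, with the Euler characteristic $\chi$ as the unit.

This product has since been expressed by differential forms \cite{AB} and by intersections \cite{fu}. It has been extended to an action of $V^\infty(X)$ on generalized valuations \cite{part4}, and to a partial product of generalized valuations under conditions on wave fronts \cite{AB}; see also \cite{BL}. These results do not cover a general continuous valuation. The closest result which does allow a continuous factor is in the appendix to \cite{fourier}, where both factors are translation invariant valuations on a linear space. Without invariance the first obstacle is approximation. Alesker conjectured in \cite{icm} that polynomial continuous valuations are dense among all continuous ones, having considered the rotation invariant case in \cite{rotation}. Even the weaker problem of approximation by quasi-smooth valuations is recorded as open in Knoerr's recent article \cite{knoerr-sphere}.

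Our aim is to remove the smoothness assumption from one of the two factors in the theorem of Alesker and Fu. Fix any smooth atlas $\ca$ on $X$. Let $CV(X,\ca)$ be the space of set functions which in every chart of $\ca$ are continuous valuations on convex sets. For $\RR^n$ with its standard chart this is the classical space $CV(\RR^n)$. We show in Theorem \ref{main} that the product extends canonically to a jointly continuous map
$$V^\infty(X)\times CV(X,\ca)\to CV(X,\ca).$$
In this way continuous valuations become a sheaf of modules over smooth ones.

Two new facts make the extension possible. The first is the approximation property: we prove Alesker's conjecture (Theorem \ref{poly-dense}), and show that the smooth valuations on $\RR^n$ are exactly the smooth vectors of the affine group in $CV(\RR^n)$ (Theorem \ref{smooth-vectors}). In particular they are dense. The second is the inequality
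$$\sup_{K\subset B}|(\psi\cdot\phi)(K)|\leq p_B(\psi)\,\sup_{K\subset B}|\phi(K)|,$$
where $K$ and $B$ are convex and compact and $p_B$ is a continuous seminorm on smooth valuations (Proposition \ref{inequality}). No derivative of $\phi$ occurs in it.

Both facts come from the integral
$$\int\phi(K\cap(x-A))\,\rho(x)\,dx.$$
As in Hadwiger's proof of the kinematic formula \cite{hadwiger}, we regard it as a valuation in $A$. If the weight $\rho$ is a polynomial, then this valuation is polynomial, whatever $\phi$ may be. The theorem of Khovanskii and Pukhlikov \cite{KP} therefore applies to it. We pass to smooth weights by S. Bernstein's method of deducing differentiability from the rate of polynomial approximation. To compare two charts we use, as in \cite{AF}, sets which are convex in both of them.

On $\RR^n$ we determine how far the assumption on the other factor can be relaxed. Multiplication by $\psi\in CV(\RR^n)$ extends continuously to $CV(\RR^n)$ if and only if $\psi$ is given on bounded families of sets by a Crofton formula
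$$\psi(K)=\int\chi(K\cap A)\,dm(A)$$
with a finite measure $m$ on convex sets (Theorem \ref{multipliers}). Such valuations form a commutative associative algebra lying strictly between $V^\infty(\RR^n)$ and $CV(\RR^n)$. It follows that the product has no separately continuous extension to all pairs of continuous valuations.

Here is the plan of the article. Section \ref{background} collects notation and known results. Section \ref{auxiliary} contains the estimates for the integral above. The approximation theorems are proved in Section \ref{approximation}, and the product is constructed in Section \ref{construction}. Section \ref{crofton} treats Crofton valuations. In Section \ref{generalized} we imbed continuous valuations into generalized ones, and deduce that invariant continuous valuations on isotropic spaces are smooth.

\section{Background.}\label{background}
Nothing in this section is new. Results of \cite{AF} and \cite{fu} are quoted with the numbering of the arXiv versions.

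\subsection{Notation.}
Throughout $V=\RR^n$ with $n\geq1$, and $D$ is the closed unit ball.

$\bullet$ For $S\subset V$ we write $\ck(S)$ for the space of non-empty convex compact subsets of $S$ with the Hausdorff metric. It is compact if $S$ is. When the empty set occurs, it is treated as an additional isolated point at which all valuations vanish.

$\bullet$ $\ck_+$ consists of the convex bodies which have $C^\infty$ boundary with positive principal curvatures and contain $0$ in the interior. For $\delta>0$ the subset $\ck_\delta\subset\ck_+$ consists of the bodies contained in $\delta D$ whose principal curvatures are all at least $1/\delta$.

$\bullet$ $h_A$ is the support function of $A$. Its norms are taken on $S^{n-1}$.

$\bullet$ For $A_1,\dots,A_k\in\ck(V)$ and $\lam\in[0,\infty)^k$ we put $A_\lam=\sum_i\lam_iA_i$. If $k=0$ this means $\{0\}$.

$\bullet$ For open $U\subset V$ the space $CV(U)$ consists of the continuous functions $\phi\colon\ck(U)\to\CC$ with $\phi(K\cup L)+\phi(K\cap L)=\phi(K)+\phi(L)$ whenever $K\cup L$ is convex. It carries the seminorms
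$$\|\phi\|_B=\max\{|\phi(K)|:\ K\in\ck(B)\},\qquad B\in\ck(U).$$
Thus $CV(V)$ is a Fr\'echet space on which the affine group $\Aff(V)$ acts continuously.

$\bullet$ For a locally integrable function $\rho$ and $A\in\ck(V)$ we define $\psi_{\rho,A}\in CV(V)$ by
$$\psi_{\rho,A}(K)=\int_{K+A}\rho(x)\,dx=\int_V\chi(K\cap(x-A))\,\rho(x)\,dx.$$

\subsection{Some convexity.}
The next lemma is Theorem 1.8.10 of \cite{schneider}, combined with the remark that $K$ and $x-A$ cannot be separated by a hyperplane if $x$ is an interior point of $K+A$, and are disjoint if $x\notin K+A$.

\begin{lemma}\label{intersections}
Let $K_j\to K$ and $A_j\to A$ in $\ck(V)$, and let $x\notin\pt(K+A)$. Then $K_j\cap(x-A_j)\to K\cap(x-A)$.
\end{lemma}

A valuation $\phi$ is {\itshape polynomial of degree at most $m$} if $x\mapsto\phi(K+x)$ is a polynomial of degree at most $m$ for each $K\in\ck(V)$.

\begin{theorem}[\cite{KP}; see \cite{rotation}, Theorem 2.3]\label{kp}
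If $\phi\in CV(V)$ is polynomial of degree at most $m$ and $A_1,\dots,A_k\in\ck(V)$, then $\phi(A_\lam)$ is a polynomial in $\lam\in[0,\infty)^k$ of degree at most $n+m$.
\end{theorem}

\subsection{Some approximation theory.}
We need two classical inequalities; see \cite{timan}. Let $Q\subset V$ be a cube. By Jackson's theorem, for $\rho\in C^N(Q)$ and $m\geq1$ there is a polynomial $p$ of degree at most $m$ with
\begin{equation}\label{jackson}
\|\rho-p\|_{C^0(Q)}\leq C(Q,N)\,m^{-N}\|\rho\|_{C^N(Q)}.
\end{equation}
By Markov's inequality, applied in one variable at a time, a polynomial $q$ on $\RR^k$ of degree at most $m$ satisfies
\begin{equation}\label{markov}
\|q\|_{C^r([0,1]^k)}\leq C(k,r)\,m^{2r}\|q\|_{C^0([0,1]^k)}.
\end{equation}

\subsection{Some valuation theory.}\label{valuations}
Let $X$ be a smooth $n$-dimensional manifold. A {\itshape smooth valuation} on $X$ \cite{part2} is a function on compact submanifolds with corners of the form
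\begin{equation}\label{forms}
P\mapsto\int_P\eta+\int_{N^*(P)}\omega.
\end{equation}
Here $\eta$ is a smooth density, $\omega$ is a smooth $(n-1)$-form on the cosphere bundle $\PP_+(T^*X)$ twisted by the orientation bundle of $X$, and $N^*(P)$ is the conormal cycle. With the quotient topology these valuations form a Fr\'echet space $V^\infty(X)$.

Formula (\ref{forms}) also applies to a compact set which is convex in some chart. The value does not depend on the chart, because conormal cycles of sets of positive reach are natural under diffeomorphisms; see \cite{RZ}. For open $U\subset V$ one obtains a continuous injection $V^\infty(U)\to CV(U)$ (\cite{AF}, Section 2 and Lemma 3.1.14). By cutting off $\eta$ and $\omega$ one sees that a smooth valuation given near a compact subset of a manifold agrees near that subset with a globally defined one.

A valuation $\phi\in CV(V)$ is {\itshape quasi-smooth} if $K\mapsto[(t,x)\mapsto\phi(tK+x)]$ is a continuous map $\ck(V)\to C^n([0,1]\times V)$. Such valuations form a Fr\'echet space $QV(V)$ with the seminorms
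$$\sup_{K\in\ck(G)}\|\phi(tK+x)\|_{C^n([0,1]\times G)},\qquad G=[-a,a]^n,\ a>0.$$

\begin{theorem}[\cite{part1}, \cite{part2}; see \cite{AF}, Proposition 1.3.3]\label{sv}
The subspace $V^\infty(V)\subset CV(V)$ coincides with the space of $\Aff(V)$-smooth vectors of $QV(V)$.
\end{theorem}

Let $\rho\in C^\infty(V)$ and $A_1,\dots,A_k\in\ck_+$. Then $\lam\mapsto\psi_{\rho,A_\lam}$ is a $C^\infty$ map $[0,\infty)^k\to V^\infty(V)$; see \cite{AF}, Lemma 3.1.4 and the proof of Lemma 3.1.5. Put
$$\ct(\rho;A_1,\dots,A_k)=\frac{\pt^k}{\pt\lam_1\dots\pt\lam_k}\Big|_0\psi_{\rho,A_\lam}.$$

\begin{theorem}[\cite{part1}, Corollary 3.1.7; \cite{AF}, Lemma 3.1.5 and Section 4]\label{series}
Every element of $V^\infty(V)$ is a sum over $k=0,\dots,n$ of series
$$\sum_{N=1}^\infty\ct(\rho_N;A_N^1,\dots,A_N^k),\qquad \rho_N\in C^\infty(V),\ A_N^i\in\ck_+,$$
which converge in $V^\infty(V)$ and satisfy
$\sum_N\|\rho_N\|_{C^L(Q)}\prod_i\|h_{A_N^i}\|_{C^L}<\infty$
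for every $L$ and every cube $Q$.
\end{theorem}

\begin{theorem}[\cite{AF}, Section 4]\label{af}
The product on $V^\infty(X)$ is continuous, commutative and associative, with unit $\chi$. It commutes with diffeomorphisms and with restriction to open subsets.
\end{theorem}

On $V$ the product satisfies
\begin{equation}\label{formula}
(\psi_{\rho,A}\cdot\phi)(K)=\int_V\phi(K\cap(x-A))\,\rho(x)\,dx
\end{equation}
for $\phi\in V^\infty(V)$, $\rho\in C^\infty(V)$, $K\in\ck(V)$, and $A\in\ck_+$ or $A=\{0\}$. This identity underlies the constructions of \cite{poly}, \cite{part1}. It is also a limiting case of \cite{fu}, Theorem 1.2, which gives it for averages over affine maps in place of translations.

\section{Auxiliary results.}\label{auxiliary}
\setcounter{subsection}{1}\setcounter{theorem}{0}
The principal result of this section is Proposition \ref{key}. It replaces Lemma 3.1.10 of \cite{AF}, in which $\phi$ is smooth. The last two lemmas will serve to compare charts.

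Let $U\subset V$ be open, let $\phi\in CV(U)$, and let $\rho$ be a continuous function on $V$. For $K\in\ck(U)$ and $A\in\ck(V)$ put
$$I_{\phi,\rho}(K,A)=\int_V\phi(K\cap(x-A))\,\rho(x)\,dx.$$
The integrand vanishes outside $K+A$. By Lemma \ref{intersections} it is continuous outside the null set $\pt(K+A)$. So the integral exists, and
\begin{equation}\label{trivial}
|I_{\phi,\rho}(K,A)|\leq\|\phi\|_K\int_{K+A}|\rho(x)|\,dx.
\end{equation}

\begin{lemma}\label{polynomial}
For fixed $K$ the function $I_{\phi,\rho}(K,\cdot)$ belongs to $CV(V)$. If $\rho$ is a polynomial of degree at most $m$, then this valuation is polynomial of degree at most $m$.
\end{lemma}
\begin{proof}
Continuity follows from Lemma \ref{intersections} and dominated convergence. Suppose that $A\cup A'$ is convex. The sets $K\cap(x-A)$ and $K\cap(x-A')$ have the convex union $K\cap(x-(A\cup A'))$ and the intersection $K\cap(x-(A\cap A'))$. Hence the integrand is additive in $A$ for each $x$; this is trivially so if one of the two sets is empty. The last assertion follows from the change of variables
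$$I_{\phi,\rho}(K,A+y)=\int_V\phi(K\cap(x-A))\,\rho(x+y)\,dx.$$
\end{proof}

\begin{proposition}\label{key}
Let $k,r\geq0$ be integers, $R>0$, and $Q=[-(k+1)R,(k+1)R]^n$. Let $\phi\in CV(U)$ and $\rho\in C^{2r+1}(V)$. Let $K\in\ck(U)$ and $A_1,\dots,A_k\in\ck(V)$ be contained in $RD$. Then the function $F(\lam)=I_{\phi,\rho}(K,A_\lam)$ belongs to $C^r([0,1]^k)$, and
$$\|F\|_{C^r([0,1]^k)}\leq C(n,k,r,R)\,\|\rho\|_{C^{2r+1}(Q)}\,\|\phi\|_K.$$
As an element of $C^r([0,1]^k)$ it depends continuously on $(A_1,\dots,A_k)\in\ck(RD)^k$.
\end{proposition}
\begin{proof}
All constants below depend only on $n,k,r,R$. Put $M=\|\rho\|_{C^{2r+1}(Q)}$. For $j\geq0$ let $p_j$ be the polynomial given by (\ref{jackson}) with $m=2^j$ and $N=2r+1$. Put $q_0=p_0$ and $q_j=p_j-p_{j-1}$ for $j\geq1$. Then $\rho=\sum_jq_j$ uniformly on $Q$, and
$$\deg q_j\leq2^j,\qquad\|q_j\|_{C^0(Q)}\leq C_1\,2^{-(2r+1)j}M.$$
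Let $F_j(\lam)=I_{\phi,q_j}(K,A_\lam)$. For $\lam\in[0,1]^k$ we have $K+A_\lam\subset Q$. Hence (\ref{trivial}) gives $F=\sum_jF_j$ and
$$\|F_j\|_{C^0([0,1]^k)}\leq C_2\,2^{-(2r+1)j}M\|\phi\|_K.$$
By Lemma \ref{polynomial} and Theorem \ref{kp}, $F_j$ is a polynomial of degree at most $n+2^j$. Therefore (\ref{markov}) yields
$$\|F_j\|_{C^r([0,1]^k)}\leq C_3\,(n+2^j)^{2r}\,2^{-(2r+1)j}M\|\phi\|_K\leq C_4\,2^{-j}M\|\phi\|_K.$$
Thus $\sum_jF_j$ converges in $C^r([0,1]^k)$, uniformly with respect to $A_1,\dots,A_k$. This proves the estimate.

Each value $F_j(\lam)$ is continuous in $(A_1,\dots,A_k)$, and $F_j$ stays in a fixed finite dimensional space of polynomials. So $F_j$ is a continuous $C^r$-valued function of $(A_1,\dots,A_k)$. By uniform convergence the same holds for $F$.
\end{proof}

For $\phi\in CV(V)$ and a compactly supported continuous function $\rho$ define $\phi*\rho\in CV(V)$ by $(\phi*\rho)(K)=\int\phi(K+y)\rho(y)\,dy$.

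\begin{corollary}\label{convolution}
If $\rho\in C^{2n+1}(V)$ has compact support, then $\phi\mapsto\phi*\rho$ is a continuous linear map $CV(V)\to QV(V)$.
\end{corollary}
\begin{proof}
Let $G=[-a,a]^n$, and let $B$ be a ball containing $2G+\supp\rho$. For $K\in\ck(G)$ and $(t,x)\in[0,1]\times G$ we have
$$(\phi*\rho)(tK+x)=I_{\phi,\rho}(B,-tK-x).$$
With $e_1,\dots,e_n$ the standard basis,
$$-tK-x=t(-K)+\sum_{i=1}^n\frac{x_i+a}{2a}\{-2ae_i\}+\{a(e_1+\dots+e_n)\}.$$
This is a Minkowski combination of $n+2$ sets with coefficients in $[0,1]$. Proposition \ref{key} with $r=n$ shows that the function $(\phi*\rho)(tK+x)$ lies in $C^n([0,1]\times G)$, depends continuously on $K$, and has norm at most $C\|\phi\|_B$ with $C$ independent of $K$ and $\phi$.
\end{proof}

\begin{lemma}\label{span}
For every $\delta>0$ the valuations $\psi_{\rho,A}$ with $\rho\in C^\infty(V)$ and $A\in\ck_\delta$ span a dense subspace of $V^\infty(V)$.
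\end{lemma}
\begin{proof}
Let $E$ be their closed span. It contains $\psi_{\rho,\{0\}}=\lim_{t\to+0}\psi_{\rho,tD}$. Let $k\geq1$ and $A_1,\dots,A_k\in\ck_+$. The support function of $A_\lam$ is linear in $\lam$, and the principal radii of curvature are eigenvalues of its Hessian. Hence $A_\lam\in\ck_\delta$ when all $\lam_i$ are positive and small. For such $\lam$ the space $E$ contains $\psi_{\rho,A_\lam}$, and so it contains its derivatives in $\lam$. Letting $\lam\to0$ we get $\ct(\rho;A_1,\dots,A_k)\in E$. Now apply Theorem \ref{series}.
\end{proof}

The following elementary fact is a uniform version of an observation made in the proof of Lemma 3.1.14 of \cite{AF}.

\begin{lemma}\label{small}
Let $g\colon U_1\to U_2$ be a diffeomorphism between open subsets of $V$, and let $S\subset U_1$ be compact. If $\delta$ is small enough, then for all $A\in\ck_\delta$ and $x\in S+A$ the set $x-A$ lies in $U_1$ and $g(x-A)$ is convex.
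\end{lemma}
\begin{proof}
We have $x-A\subset S+2\delta D$, so for small $\delta$ all these sets lie in a fixed compact subset of $U_1$. Let $u$ be the signed distance to $\pt(x-A)$, negative inside, and let $\gamma=g^{-1}$. Let $w\neq0$ be tangent to the boundary of $g(x-A)$, and put $v=d\gamma(w)$. Then $|v|\geq c|w|$ and
$$d^2(u\circ\gamma)(w,w)=d^2u(v,v)+du(d^2\gamma(w,w))\geq\delta^{-1}|v|^2-C|w|^2,$$
where $c,C>0$ depend only on $g$ and $S$. For small $\delta$ this is positive. The compact connected set $g(x-A)$ is then locally convex, and hence convex by the Tietze--Nakajima theorem.
\end{proof}

\section{Approximation of continuous valuations.}\label{approximation}
\setcounter{subsection}{1}\setcounter{theorem}{0}
For $U=V$ the first theorem is the conjecture from \cite{icm}. Its proof uses only Lemma \ref{polynomial} and the estimate (\ref{trivial}).

\begin{theorem}\label{poly-dense}
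Let $U\subset V$ be open, $\phi\in CV(U)$, $B\in\ck(U)$, and $\eps>0$. There exists a polynomial valuation $\phi'\in CV(V)$ with $\|\phi-\phi'\|_B<\eps$. In particular, polynomial valuations are dense in $CV(V)$.
\end{theorem}
\begin{proof}
By uniform continuity of $\phi$ on compact families, there is $\delta>0$ such that $B'=B+\delta D\subset U$ and
$$|\phi(K+x)-\phi(K)|\leq\eps/2\qquad\mbox{for } K\in\ck(B),\ |x|\leq\delta.$$
Let $\rho\geq0$ be continuous, with support in $\delta D$ and integral $1$. For $K\in\ck(B)$ we have $I_{\phi,\rho}(B',-K)=\int\phi(K+x)\rho(x)\,dx$, and this differs from $\phi(K)$ by at most $\eps/2$. By the Weierstrass theorem there is a polynomial $p$ with
$$\|\phi\|_{B'}\int_{B'+(-B)}|\rho-p|\,dx<\eps/2.$$
Define $\phi'(K)=I_{\phi,p}(B',-K)$ for all $K\in\ck(V)$. This is a polynomial continuous valuation by Lemma \ref{polynomial}. Applying (\ref{trivial}) to the weight $\rho-p$ we get $\|\phi-\phi'\|_B<\eps$.
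\end{proof}

Next we show that quasi-smoothness can be omitted from Theorem \ref{sv}. For valuations on polytopes, Knoerr \cite{knoerr-sphere} deduced from affine smoothness that $\phi(tP+x)$ is smooth up to $t=0$ for each fixed polytope $P$. Here we need estimates which are uniform in the convex set, and Corollary \ref{convolution} supplies them.

\begin{theorem}\label{smooth-vectors}
A valuation $\phi\in CV(V)$ belongs to $V^\infty(V)$ if and only if $g\mapsto g\phi$ is a $C^\infty$ map $\Aff(V)\to CV(V)$.
\end{theorem}
\begin{proof}
Necessity follows from Theorem \ref{sv}, since the inclusion $QV(V)\to CV(V)$ is continuous.

For the converse let $E$ be the standard fundamental solution of a power $\Delta^M$ of the Laplacian. It is smooth away from $0$, and we take $M$ so large that $E\in C^{2n+1}(V)$. Let $\rho_1$ be the product of $E$ with a compactly supported smooth function equal to $1$ near $0$. Then the Dirac measure at $0$ equals $\Delta^M\rho_1+\rho_2$ with $\rho_2\in C_c^\infty(V)$.

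For a smooth vector $\theta\in CV(V)$ put $\Delta^M\theta=\Delta_y^M|_{y=0}\,\theta(\cdot+y)\in CV(V)$. Testing the last identity on the smooth functions $y\mapsto\theta(K+y)$ gives $\theta=(\Delta^M\theta)*\rho_1+\theta*\rho_2$. In particular, if $\phi$ is a smooth vector, then
$$g\phi=(\Delta^M(g\phi))*\rho_1+(g\phi)*\rho_2,\qquad g\in\Aff(V).$$
The map $(g,y)\mapsto(g\phi)(\cdot+y)$ is smooth with values in $CV(V)$, and hence so is $g\mapsto\Delta^M(g\phi)$. By Corollary \ref{convolution} the right hand side is a smooth function of $g$ with values in $QV(V)$. Theorem \ref{sv} now gives $\phi\in V^\infty(V)$.
\end{proof}

\begin{corollary}\label{dense}
For every open $U\subset V$, $\phi\in CV(U)$ and $B\in\ck(U)$ there are $\phi_j\in V^\infty(V)$ with $\|\phi-\phi_j\|_B\to0$. In particular, $V^\infty(V)$ is dense in $CV(V)$.
\end{corollary}
\begin{proof}
By Theorem \ref{poly-dense} we may assume that $\phi\in CV(V)$. Smooth vectors are dense in every continuous representation of a Lie group in a Fr\'echet space, so the claim follows from Theorem \ref{smooth-vectors}.
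\end{proof}

\section{Construction of the product.}\label{construction}
We first define the product on an open subset of $V$. Then we show that the definitions in two charts agree.

\subsection{The product in one chart.}
Let $U\subset V$ be open.

\begin{proposition}\label{inequality}
For every $B\in\ck(U)$ there is a continuous seminorm $p_B$ on $V^\infty(U)$ such that
\begin{equation}\label{basic}
\|\psi\cdot\phi\|_B\leq p_B(\psi)\,\|\phi\|_B
\end{equation}
for all $\psi,\phi\in V^\infty(U)$.
\end{proposition}
\begin{proof}
We first show that for fixed $\psi$ the inequality holds with some finite constant. The product commutes with restrictions, and near $B$ both factors agree with elements of $V^\infty(V)$. So we may assume that $U=V$.

Let $\psi=\ct(\rho;A_1,\dots,A_k)$ and $K\in\ck(B)$. Since the product of smooth valuations is continuous, we may differentiate (\ref{formula}) and obtain
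$$(\psi\cdot\phi)(K)=\frac{\pt^k}{\pt\lam_1\dots\pt\lam_k}\Big|_0I_{\phi,\rho}(K,A_\lam).$$
This expression is homogeneous of degree one under dilation of each $A_i$. Rescale so that $\|h_{A_i}\|_{C^0}=1$, which implies $A_i\subset D$, and apply Proposition \ref{key} with $r=k$. The result is
$$\|\ct(\rho;A_1,\dots,A_k)\cdot\phi\|_B\leq C\,\|\rho\|_{C^{2k+1}(Q)}\prod_{i=1}^k\|h_{A_i}\|_{C^0}\cdot\|\phi\|_B,$$
where $C$ and $Q$ depend only on $n,k,B$. For a general $\psi$ we sum these estimates over the series of Theorem \ref{series}, and get a finite constant.

Returning to arbitrary $U$, put
$$p_B(\psi)=\sup\{\|\psi\cdot\phi\|_B:\ \phi\in V^\infty(U),\ \|\phi\|_B\leq1\}.$$
We have shown that this is finite, and (\ref{basic}) holds. A pointwise finite supremum of continuous seminorms on a Fr\'echet space is continuous by the Banach--Steinhaus theorem.
\end{proof}

Now let $\psi\in V^\infty(U)$ and $\phi\in CV(U)$. Given $B\in\ck(U)$, Corollary \ref{dense} provides $\phi_j\in V^\infty(U)$ with $\|\phi-\phi_j\|_B\to0$. We define
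\begin{equation}\label{definition}
(\psi\cdot\phi)(K)=\lim_{j\to\infty}(\psi\cdot\phi_j)(K),\qquad K\in\ck(B).
\end{equation}
By (\ref{basic}) the limit exists uniformly on $\ck(B)$ and does not depend on the sequence. It does not depend on $B$ either, because a sequence which is suitable for $B$ is suitable for $K$. Every point of $\ck(U)$ has a neighborhood of the form $\ck(B)$. Hence $\psi\cdot\phi\in CV(U)$.

\begin{lemma}\label{local}
The product (\ref{definition}) is bilinear, agrees with the usual one for smooth $\phi$, and commutes with restriction to open subsets. For all $\phi\in CV(U)$ it satisfies (\ref{basic}), it satisfies (\ref{formula}) for $K\in\ck(U)$, and
$$\chi\cdot\phi=\phi,\qquad(\psi_1\cdot\psi_2)\cdot\phi=\psi_1\cdot(\psi_2\cdot\phi).$$
\end{lemma}
\begin{proof}
For smooth $\phi$ one may take a constant sequence in (\ref{definition}). The other assertions are obtained by passing to the limit from $\phi_j$, which may be chosen in $V^\infty(V)$. For (\ref{formula}) one uses (\ref{trivial}). For the last identity note that the smooth valuations $\psi_2\cdot\phi_j$ converge to $\psi_2\cdot\phi$ in $\|\cdot\|_B$, so they may be used to compute $\psi_1\cdot(\psi_2\cdot\phi)$.
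\end{proof}

\subsection{The product on a manifold.}
Let $g\colon U_1\to U_2$ be a diffeomorphism between open subsets of $V$. Call $K\in\ck(U_1)$ {\itshape biconvex} if $g(K)$ is convex. A sequence which approximates a valuation on the convex sets of one chart gives no control on those of the other. For this reason the next lemma does not follow formally from Theorem \ref{af}.

\begin{lemma}\label{comparison}
Let $\phi_1\in CV(U_1)$ and $\phi_2\in CV(U_2)$. Assume that $U_1$ is covered by open sets $O$ such that $\phi_1(L)=\phi_2(gL)$ for all biconvex $L\subset O$. Then
\begin{equation}\label{compare}
(\psi\cdot\phi_1)(K)=(g_*\psi\cdot\phi_2)(gK)
\end{equation}
for every biconvex $K$ and every $\psi\in V^\infty(U_1)$.
\end{lemma}
\begin{proof}
Fix $K$. By Lemma \ref{small} and the Lebesgue covering lemma there is $\delta>0$ with the following property: for $A\in\ck_\delta$ and $x\in K+A$ the set $x-A$ is biconvex and lies in one of the sets $O$.

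By Lemma \ref{local} both sides of (\ref{compare}) are continuous and linear in $\psi$, and depend only on the restriction of $\psi$ to a neighborhood of $K$. So we may assume that $\psi$ is defined on $V$, and then by Lemma \ref{span} that $\psi=\psi_{\rho,A}$ with $A\in\ck_\delta$.

For $x\in K+A$ put $L_x=K\cap(x-A)$. Then $gL_x=gK\cap g(x-A)$ is a convex subset of $gK$, and $\phi_2(gL_x)=\phi_1(L_x)$. Choose $\theta_j\in V^\infty(U_2)$ with $\|\phi_2-\theta_j\|_{gK}\to0$. By Theorem \ref{af} and (\ref{formula}),
$$(g_*\psi\cdot\theta_j)(gK)=(\psi\cdot g^*\theta_j)(K)=\int_{K+A}\theta_j(gL_x)\,\rho(x)\,dx.$$
The left hand side tends to $(g_*\psi\cdot\phi_2)(gK)$ by definition. On the right $\theta_j(gL_x)\to\phi_1(L_x)$ uniformly in $x$. Hence the right hand side tends to $\int_{K+A}\phi_1(L_x)\rho(x)\,dx$, which is $(\psi\cdot\phi_1)(K)$ by Lemma \ref{local}.
\end{proof}

Let $\ca$ be an atlas on a smooth $n$-dimensional manifold $X$. By this we mean any family of smooth open imbeddings $f\colon U_f\to V$ whose domains cover $X$. A set $K\subset U_f$ is {\itshape $f$-convex} if $f(K)\in\ck(V)$.

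\begin{definition}
The space $CV(X,\ca)$ consists of the functions $\phi$, defined on the sets which are $f$-convex for some $f\in\ca$, such that $f_*\phi\colon K\mapsto\phi(f^{-1}K)$ belongs to $CV(f(U_f))$ for every $f\in\ca$. Its topology is given by the seminorms
$$\|\phi\|_{f,B}=\|f_*\phi\|_{f(B)},\qquad f\in\ca,\quad B\ \mbox{an $f$-convex set}.$$
For open $W\subset X$ the space $CV(W,\ca)$ is defined by restricting the charts to $W$.
\end{definition}

For example, the gnomonic atlas on a sphere gives the continuous valuations on spherically convex bodies contained in open hemispheres, and the Klein model gives those on hyperbolic convex bodies. For every atlas, including the maximal one, $CV(X,\ca)$ contains $V^\infty(X)$ as well as all valuations (\ref{forms}) with continuous $\eta$ and $\omega$.

\begin{theorem}\label{main}
Let $X$ be a smooth manifold with an arbitrary atlas $\ca$. The product of smooth valuations has a unique bilinear extension
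$$V^\infty(X)\times CV(X,\ca)\to CV(X,\ca)$$
with the following property: for every $f\in\ca$ and every $f$-convex $B$ there is a continuous seminorm $p_{f,B}$ on $V^\infty(X)$ such that
$$\|\psi\cdot\phi\|_{f,B}\leq p_{f,B}(\psi)\,\|\phi\|_{f,B}.$$
This extension is jointly continuous and makes $CV(X,\ca)$ a module over $V^\infty(X)$ on which $\chi$ acts as the identity. It commutes with diffeomorphisms, with restriction to open subsets, and with passage to a smaller atlas.
\end{theorem}
\begin{proof}
For an $f$-convex set $K$ put $(\psi\cdot\phi)(K)=(f_*\psi\cdot f_*\phi)(f(K))$. If $K$ is also $\tilde f$-convex, then Lemma \ref{comparison} for the map $\tilde f\circ f^{-1}$ on $f(U_f\cap U_{\tilde f})$ shows that $\tilde f$ gives the same value. So $\psi\cdot\phi$ is a well defined element of $CV(X,\ca)$. All the listed properties follow from this definition and Lemma \ref{local}.

To prove uniqueness fix $f$ and $B$. By Corollary \ref{dense} and cutting off, there are $\phi_j\in V^\infty(X)$ with $\|\phi-\phi_j\|_{f,B}\to0$. The inequality forces $(\psi\cdot\phi)(B)=\lim_j(\psi\cdot\phi_j)(B)$.
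\end{proof}

\begin{corollary}\label{sheaf}
The assignment $W\mapsto CV(W,\ca)$ is a sheaf of modules over the sheaf of smooth valuations on $X$.
\end{corollary}
\begin{proof}
Only the sheaf axioms remain to be checked. Consider a cubical grid in $V$, and let $F$ run over its closed cells of all dimensions. Using additivity along one hyperplane of the grid after another, we find that any valuation defined on the convex compact subsets of a convex compact set $K$ satisfies
\begin{equation}\label{grid}
\phi(K)=\sum_F(-1)^{n-\dim F}\phi(K\cap F).
\end{equation}

Suppose that compatible continuous valuations are given on the members of an open covering of $U\subset V$. For $K\in\ck(U)$ take a grid so fine that each cell meeting a fixed compact neighborhood of $K$ in $U$ lies in a member of the covering. Define $\phi(K)$ by (\ref{grid}); this is the only possible choice. Two such grids give the same value: apply (\ref{grid}) for each grid to the pieces cut out by the other. Clearly $\phi$ is additive and extends the given valuations. After a generic translation of the grid we have $0\notin\pt(K+(-F))$ for all $F$. Then $\phi$ is continuous at $K$ by Lemma \ref{intersections}.

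Thus compatible local sections on $X$ can be glued uniquely in each chart. The results agree on sets which are convex in two charts by Lemma \ref{comparison} with $\psi=\chi$.
\end{proof}

\section{The algebra of Crofton valuations.}\label{crofton}
\setcounter{subsection}{1}\setcounter{theorem}{0}
In this section we work on $V$, and find all valuations which can take the place of the smooth factor. We use the standard fact that intersection of compact sets is upper semicontinuous, and hence a Borel map.

\begin{definition}
We call $\psi\in CV(V)$ a {\itshape Crofton valuation} if for each $B\in\ck(V)$ there is a finite complex Borel measure $m$ with compact support in $\ck(V)$ such that
\begin{equation}\label{cr}
\psi(K)=\int\chi(K\cap A)\,dm(A)\qquad\mbox{for all }K\in\ck(B).
\end{equation}
The space of Crofton valuations is denoted by $M(V)$.
\end{definition}

The idea that such a valuation should act by averaging over intersections appears in \cite{fu} for smooth families of sets, and in \cite{IMV} for discrete ones. Crofton formulas for smooth valuations on compact manifolds were obtained by Faifman and Hofst\"atter \cite{FH} by other methods.

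\begin{theorem}\label{multipliers}
Let $\psi\in CV(V)$. The map $V^\infty(V)\to CV(V)$, $\phi\mapsto\phi\cdot\psi$, extends to a continuous operator on $CV(V)$ if and only if $\psi\in M(V)$. The extension is unique. If it is denoted by $\phi\mapsto\psi\cdot\phi$, then for any $B$ and $m$ as in (\ref{cr})
\begin{equation}\label{cr-product}
(\psi\cdot\phi)(K)=\int\phi(K\cap A)\,dm(A),\qquad\phi\in CV(V),\ K\in\ck(B).
\end{equation}
\end{theorem}
\begin{proof}
Assume (\ref{cr}), and let $K\in\ck(B)$. Let $\phi=\psi_{\rho,L}$ with $\rho$ smooth and $L\in\ck_+$. Lemma \ref{local} and Fubini's theorem give
\begin{align*}
(\phi\cdot\psi)(K)&=\int_V\psi(K\cap(x-L))\rho(x)\,dx\\
&=\int\!\!\int_V\chi(K\cap A\cap(x-L))\rho(x)\,dx\,dm(A)=\int\phi(K\cap A)\,dm(A).
\end{align*}
The first and the last expressions are continuous in $\phi\in V^\infty(V)$. By Lemma \ref{span} they agree for all smooth $\phi$. Hence $\|\phi\cdot\psi\|_B\leq\|m\|\,\|\phi\|_B$, where $\|m\|$ is the total variation. By Corollary \ref{dense} the map has a unique continuous extension, and it satisfies (\ref{cr-product}).

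Conversely, assume that the extension exists. Fix $B$ and put $B'=B+D$. There are $C>0$ and $B''\in\ck(V)$ such that $|(\phi\cdot\psi)(B')|\leq C\|\phi\|_{B''}$ for all smooth $\phi$. By the Hahn--Banach and Riesz theorems there is a finite measure $m$ on the compact space $\ck(B'')$ with
\begin{equation}\label{riesz}
(\phi\cdot\psi)(B')=\int\phi(A)\,dm(A),\qquad\phi\in V^\infty(V).
\end{equation}
Let $K\in\ck(B)$. For $j\geq1$ choose $L_j\in\ck_+$ and a smooth compactly supported $\rho_j\geq0$ of integral $1$ such that
$$K\subset x-L_j\subset K+j^{-1}D\qquad\mbox{for all }x\in\supp\rho_j.$$
Substitute $\phi=\psi_{\rho_j,L_j}$ into (\ref{riesz}). By Lemma \ref{local} the left hand side is $\int\psi(x-L_j)\rho_j(x)\,dx$, which tends to $\psi(K)$. On the right hand side
$$\chi(K\cap A)\leq\psi_{\rho_j,L_j}(A)\leq\chi((K+j^{-1}D)\cap A),$$
so the integrand is bounded and tends to $\chi(K\cap A)$ for every $A$. This proves (\ref{cr}).
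\end{proof}

\begin{corollary}\label{algebra}
With the product (\ref{cr-product}), $M(V)$ is a commutative associative algebra with unit $\chi$. It contains $V^\infty(V)$ as a proper subalgebra, and $CV(V)$ is a module over it.
\end{corollary}
\begin{proof}
Let $\psi_1,\psi_2\in M(V)$ be represented on $\ck(B)$ by $m_1,m_2$. For $\phi\in CV(V)$ and $K\in\ck(B)$ two applications of (\ref{cr-product}) give
$$(\psi_1\cdot(\psi_2\cdot\phi))(K)=\iint\phi(K\cap A_1\cap A_2)\,dm_1(A_1)\,dm_2(A_2).$$
Taking $\phi=\chi$ we see that $\psi_1\cdot\psi_2=\psi_2\cdot\psi_1$, and that this valuation is represented by the image of $m_1\times m_2$ under intersection, with the empty intersections discarded. So it lies in $M(V)$, and by (\ref{cr-product}) the displayed expression equals $((\psi_1\cdot\psi_2)\cdot\phi)(K)$.

By Theorems \ref{main} and \ref{multipliers} every smooth valuation lies in $M(V)$, and its action is the one defined in Section \ref{construction}. Finally $\psi_{\rho,A}\in M(V)$ for every locally integrable $\rho$ and every $A\in\ck(V)$. For $A=\{0\}$ and $\rho$ continuous but not smooth, this valuation is not smooth.
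\end{proof}

\begin{corollary}\label{sharp}
One has $M(V)\neq CV(V)$. The product of smooth valuations has no separately continuous bilinear extension $CV(V)\times CV(V)\to CV(V)$.
\end{corollary}
\begin{proof}
Let $w\colon\RR\to\RR$ be continuous with infinite variation on $[0,1]$, and put $\psi(K)=w(h_K(e_1))$. If $K\cup L$ is convex, then $h_{K\cup L}=\max(h_K,h_L)$ and $h_{K\cap L}=\min(h_K,h_L)$. Hence $\psi\in CV(V)$. On the segment $[0,te_1]$ it takes the value $w(t)$. On the other hand $\chi([0,te_1]\cap A)$ is monotone in $t\in[0,1]$ for every $A$. So (\ref{cr}) would bound the variation of $w$ by $\|m\|$. Thus $\psi\notin M(V)$.

By Corollary \ref{dense} a separately continuous extension would agree with the product of Theorem \ref{main} on $V^\infty(V)\times CV(V)$. Theorem \ref{multipliers} would then give $M(V)=CV(V)$.
\end{proof}

\section{Continuous and generalized valuations.}\label{generalized}
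\setcounter{subsection}{1}\setcounter{theorem}{0}
We recall some facts from \cite{part4}. A compactly supported smooth valuation $\psi\in V_c^\infty(X)$ has an integral $\int\psi$. It equals $\psi(P)$ for any compact smooth domain $P$ containing $\supp\psi$ in its interior. By continuity $P$ may also be a convex body in a chart. The space of {\itshape generalized valuations} $V^{-\infty}(X)$ is the dual of $V_c^\infty(X)$. These spaces form a sheaf of modules over smooth valuations, and $V^\infty(X)$ is imbedded into $V^{-\infty}(X)$ by $\langle\phi,\psi\rangle=\int\psi\cdot\phi$.

\begin{theorem}\label{imbedding}
The imbedding $V^\infty(X)\to V^{-\infty}(X)$ extends to a canonical injective homomorphism of $V^\infty(X)$-modules $\iota\colon CV(X,\ca)\to V^{-\infty}(X)$. It is characterized by
\begin{equation}\label{pairing}
\langle\iota\phi,\psi\rangle=(\psi\cdot\phi)(B)
\end{equation}
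whenever $f\in\ca$ and $\supp\psi$ lies in the interior of the $f$-convex set $B$.
\end{theorem}
\begin{proof}
By Theorem \ref{main}, formula (\ref{pairing}) defines a generalized valuation $\iota_B\phi$ on the interior of $B$. If $\phi_j$ are smooth and $\|\phi-\phi_j\|_{f,B}\to0$, then $\langle\iota_B\phi,\psi\rangle=\lim_j\int\psi\cdot\phi_j$. The same sequence serves for any $f$-convex $B'\subset B$. Hence $\iota_{B'}\phi$ is the restriction of $\iota_B\phi$.

Let $B_1$ and $B_2$ be convex in two charts. By Lemma \ref{small} each common interior point has a neighborhood $B'\subset B_1\cap B_2$ which is convex in both. So $\iota_{B_1}\phi$ and $\iota_{B_2}\phi$ agree near that point. By the sheaf property we obtain a unique $\iota\phi\in V^{-\infty}(X)$ satisfying (\ref{pairing}). It is clear from (\ref{pairing}) that $\iota$ extends the imbedding of smooth valuations and is a homomorphism of modules.

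Suppose that $\iota\phi=0$, and work in a chart. Let $A\in\ck_+$ and $\rho\in C_c^\infty(V)$ be such that $\supp\rho+(-A)$ lies in the interior of $B$. The support of $\psi_{\rho,A}$ is contained in this set. By (\ref{pairing}) and Lemma \ref{local} we get $\int\phi(x-A)\rho(x)\,dx=0$. Hence $\phi$ vanishes on all smooth positively curved bodies in the interior of $B$. Since $B$ is arbitrary and $\phi$ is continuous, $\phi=0$.
\end{proof}

\begin{corollary}\label{isotropic}
Let a Lie group $G$ act smoothly on $X$, so that the induced action on $\PP_+(T^*X)$ is transitive. Let $\ca$ be a $G$-invariant atlas. Then every $G$-invariant element of $CV(X,\ca)$ is a smooth valuation.
\end{corollary}
\begin{proof}
Evaluating a generalized valuation on the valuations (\ref{forms}) with compactly supported $\eta$ and $\omega$, one obtains a generalized function on $X$ and a current on $\PP_+(T^*X)$. It belongs to $V^\infty(X)$ if and only if both are smooth (\cite{AB}, Section 8). If $\phi$ is invariant, then so are $\iota\phi$ and these two objects. An invariant generalized section of an equivariant vector bundle over a homogeneous space is smooth. Hence $\iota\phi=\iota\theta$ for some $\theta\in V^\infty(X)$, and $\phi=\theta$ by Theorem \ref{imbedding}.
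\end{proof}

Thus on isotropic spaces the classification of invariant continuous valuations reduces to that of smooth ones. For spheres and real hyperbolic spaces the continuous classification is the analogue of Hadwiger's theorem. It was recently proved by Knoerr \cite{knoerr-sphere}, \cite{knoerr-hyp}, and for the sphere independently by Wang and Wu \cite{WW}. Corollary \ref{isotropic} applies also to complex space forms, where the smooth invariant valuations are described in \cite{BFS}.

\end{document}
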